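\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem*{cited}{Theorem}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bP}{\mathbf P}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\im}{im}

\title[Kodaira vanishing fails for liftable varieties]{Kodaira vanishing fails for liftable varieties: the Deligne--Illusie--Raynaud theorem is sharp}
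\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Deligne, Illusie and Raynaud proved that $H^i(X,L^{-1})=0$ for $i<\min(\dim X,p)$ when $X$ is smooth and projective in characteristic $p$, $X$ lifts modulo $p^2$, and $L$ is ample. We show that this range is optimal for every prime and in every dimension. For each $n>p$ we construct a smooth polarized $n$-fold which lifts to the Witt vectors and has $H^i(X,L^{-1})\neq0$ for all $p\le i\le n$. We also show that a lifting to a ramified ring of characteristic zero implies no vanishing in any degree $1\le i\le n$, even for surfaces. Finally, for each $p$ we give an explicit smooth Fano scheme over $\Z$ whose reduction modulo $p$ violates Kodaira vanishing.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $p$ is any prime, $k$ is an algebraically closed field of characteristic $p$, and $W=W(k)$. A subscript $k$ denotes the special fibre, and $F$ is the absolute Frobenius.

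\subsection*{What was known}
Deligne and Illusie \cite{DI} used the differences between local Frobenius liftings modulo $p^2$ to decompose the de Rham complex in degrees less than $p$. Ogus and Vologodsky \cite{OV} developed this into a nonabelian Hodge theory. Lan, Sheng and Zuo \cite{LSZ} constructed an inverse Cartier transform by exponentiating the Deligne--Illusie cocycle against a Higgs field of exponent less than $p$. The bound $p$ enters because one has to divide by factorials, and it reappears in the basic application.

\begin{cited}[Deligne--Illusie--Raynaud {\cite[Cor.~2.8]{DI}}]
Let $X_0$ be a smooth projective $k$-variety of dimension $n$ which lifts to $W_2(k)$, and let $L$ be ample on $X_0$. Then
\begin{equation}\label{DIR}
H^b(X_0,\Omega^a\otimes L^{-1})=0\qquad\text{for } a+b<\min(n,p).
\end{equation}
\end{cited}

Without a lifting, Kodaira vanishing is false \cite{R1,Mu,LR}, even for Fano varieties \cite{To,WW}. With a lifting, one asks whether the bound $p$ is only an artefact of the method.

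For Hodge--de Rham degeneration this was answered by Petrov \cite{P1}, who constructed a liftable variety of dimension $p+1$ whose spectral sequence does not degenerate. That theorem does not decide the question for vanishing. On the positive side, the bound $p$ in \eqref{DIR} can be removed for $F$-split varieties of dimension $p+1$ (Achinger--Suh \cite{AS}), for all quasi-$F$-split varieties (Petrov \cite{P2}), and for Hodge--Tate split varieties (Ishizuka--Yoshikawa \cite{IY}). To our knowledge, no smooth projective counterexample to Kodaira vanishing was known to lift to $W_2(k)$, or to any discrete valuation ring of characteristic zero.

\subsection*{New results}

\begin{mainthm}\label{A}
For every prime $p$ and every $n>p$ there are a smooth projective $W$-scheme $X$ of relative dimension $n$, with geometrically connected fibres, and an ample line bundle $L$ on $X$, such that
\[
H^i(X_k,L^{-1})\neq 0\qquad\text{for all } p\le i\le n .
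\]
\end{mainthm}

Together with \eqref{DIR}, this settles the question in every degree and dimension. For $0\le i<n$, the group $H^i(L^{-1})$ vanishes for all smooth polarized $n$-folds that lift to $W_2(k)$, or to $W$, if and only if $i<p$. In particular, the least dimension of a counterexample that lifts to $W$ is exactly $p+1$. On the varieties of Theorem~\ref{A}, the sheaf $\Omega^p$ also contains an ample line bundle (Corollary~\ref{forms}).

If the lifting is allowed to be ramified, only the trivial vanishing in degree zero survives.

\begin{mainthm}\label{B}
Let $O=W[p^{1/(2p+1)}]$. For every $n\ge2$ there are a smooth projective $O$-scheme $X$ of relative dimension $n$, with geometrically connected fibres, and an ample line bundle $L$ on $X$, such that
\[
H^i(X_k,L^{-1})\neq 0\qquad\text{for all } 1\le i\le n .
\]
In particular, in every characteristic there is a smooth polarized surface that lifts to characteristic zero and violates Kodaira vanishing.
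\end{mainthm}

At the cost of a larger dimension, there are explicit rational examples over $\Z$. We write $\Gamma^p$ for the $p$-th divided power.

\begin{mainthm}\label{C}
Let $m=\binom{p+1}{2}+2$, let $\cQ$ be the universal rank two quotient of $\Z^m$ on the Grassmannian, and let $X=\Proj\Sym(\Gamma^p\cQ)$. Then $X$ is a smooth Fano scheme over $\Z$ of relative dimension $p(p+2)$. It has a very ample line bundle $L$ with
\[
H^1(X_k,K_X\otimes L)\cong \Sym^{p-2}(k^m)\neq0 .
\]
\end{mainthm}

For $p=2$ this $X$ is the Hilbert scheme of two points on $\mathbb P^4$. We do not claim that the ramification index in Theorem~\ref{B} or the dimension in Theorem~\ref{C} is minimal.

\subsection*{The idea, and its sources}
On a suitable compact unitary Shimura variety $S$, the Lie algebra of a $p$-divisible group has, modulo $p$, a direct summand $V$ such that $F^*V$ contains an ample line bundle $\omega$. (For Frobenius instability of this kind on Shimura curves, see \cite{SZZ}.) Since $F^*V\subset\Sym^pV$, the Koszul resolution of $\Sym^pV$ gives a nonzero class in
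\[
H^{r-1}\bigl(S_k,\Lambda^rV\otimes V^{\otimes(p-r)}\otimes\omega^{-1}\bigr)
\]
for some $r$. The key point is that $\Lambda^rV$ is again a summand of the Lie algebra of a $p$-divisible group that lifts to $W$. Hence each of the $p-r+1$ factors $\Lambda^rV,V,\dots,V$ occurs in degree one in the cohomology of a liftable classifying stack over $S$. The total degree is $(r-1)+(p-r+1)=p$. We then approximate the stack by a variety that is finite over $S$, so that $\omega$ stays ample. Over a ramified base we can lift a Frobenius twist directly, and the class appears in degree one.

Exterior powers of one-dimensional $p$-divisible modules were studied, using displays, by Hedayatzadeh \cite{He}; we give the short construction we need. The approximation of classifying stacks goes back to Godeaux, Serre and Raynaud \cite{R2}, and is used in \cite{ABM,P1}; we prove a relative version. The inclusion $F^*V\subset \Sym^pV$ also underlies Petrov's obstruction class \cite{P1}. Theorem~\ref{C} is inspired by \cite{LR,To}, where Frobenius pullbacks of homogeneous bundles are used; we replace $F^*\cQ$ by $\Gamma^p\cQ$, which is defined over $\Z$. Its proof, in Section~\ref{fano}, is independent of the rest.

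\section{The base}

Let $K/\Q_p$ be a finite extension. Embed its residue field $\kappa$ in $k$ and put $O=\cO_K\otimes_{W(\kappa)}W$. For an $O$-scheme $S$, let $\widehat S$ be its $p$-adic completion. For a $p$-divisible group $Y$ over $\widehat S$, let $Y^\vee$ be its Serre dual and $\omega_Y=(\Lie Y)^\vee$.

\begin{proposition}\label{base}
Let $n\ge2$. There exist a smooth projective $O$-scheme $S$ of relative dimension $n$ with connected special fibre, an ample line bundle $\omega$ on $S$, and a $p$-divisible group $\cG$ over $\widehat S$ with an action of $\cO_K$, such that $\omega_{\cG}=\omega|_{\widehat S}$ and $\cO_K$ acts on $\omega_\cG$ through $\cO_K\to O$.
\end{proposition}

\begin{proof}
Everything except ampleness is contained in Harris--Taylor \cite[\S I.7, \S III.4, Lemma III.4.1]{HT}; see also \cite{TY}. We recall their result.

Choose a totally real field $E^+$ with $E^+\otimes\Q_p\cong K$, using Krasner's lemma, and an imaginary quadratic field $E_0$ in which $p$ splits. The field $E^+E_0$ has two places $w,\bar w$ above $p$. Put $h=n+1$. Take a division algebra of dimension $h^2$ over $E^+E_0$, split at $w$, and a unitary group of signature $(1,n)$ at one real place and $(0,h)$ at the others, as in \cite[\S I.7]{HT}. Take a level that is maximal at $p$ and sufficiently small away from $p$.

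The associated moduli scheme is smooth and projective over $\cO_K$, of relative dimension $n$. Let $S$ be a connected component of its base change to $O$. Then $S_k$ is connected. The universal abelian scheme $A$ has a prime-to-$p$ polarization. Write $\pm$ for the decomposition under $\cO_{E_0}\otimes\Z_p=\Z_p\times\Z_p$, with $+$ corresponding to $w$. The ring $M_h(\cO_K)$ acts on $A[w^\infty]$ and on $(\Lie A)^+$. The latter has rank $h$, and $\cO_K$ acts on it through the structure map. Let $\varepsilon\in M_h(\cO_K)$ be an idempotent of rank one. Put $\cG=\varepsilon A[w^\infty]$ and $\omega^{-1}=\varepsilon(\Lie A)^+$.

It suffices to check ampleness on $S_k$. Let $\mathcal E=(\Lie A_k)^\vee$ and $\mathcal H=H^1_{\rm dR}(A_k/S_k)$. By the polarization, the Hodge filtration of $\mathcal H^+$ has graded pieces $\mathcal E^+$ and $(\mathcal E^-)^\vee$. The conjugate filtration has their Frobenius pullbacks as graded pieces. Thus $\det\mathcal H^+\cong(\det\mathcal H^+)^{p}$, and $\det\mathcal E^+$ and $\det \mathcal E^-$ are numerically equivalent. As $\det\mathcal E^+=\omega^{h}$, the bundle $\det\mathcal E$ is numerically equivalent to $\omega^{2h}$. Finally, $\det\mathcal E$ is ample: $S_k$ is proper, its map to the Siegel moduli space has finite fibres, and the Hodge line bundle is ample there \cite[Ch.~V, \S2]{FC}.
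\end{proof}

\section{From classifying stacks to varieties}

For a coalgebra $D$ with a distinguished group-like element $1$, let $C(D)$ be the complex with $C(D)^t=D^{\otimes t}$ and differential
\[
x\longmapsto 1\otimes x+\sum_{i=1}^t(-1)^i\Delta_i(x)+(-1)^{t+1}x\otimes 1 ,
\]
where $\Delta_i$ is comultiplication on the $i$-th factor. Let $G$ be a finite locally free group scheme over a scheme $T$, and regard $\cO_G$ as a sheaf of Hopf algebras on $T$. For a vector bundle $N$ on $T$, the cohomology of its pullback to $BG=[T/G]$ is
\[
H^i(BG,N)=\mathbb H^i(T,C(\cO_G)\otimes N).
\]

\begin{proposition}\label{approx}
Let $O$ be a complete discrete valuation ring with residue field $k$. Let $S$ be a smooth projective $O$-scheme of relative dimension $n\ge1$ with $S_k$ connected, let $\omega$ be ample on $S$, and let $G$ be a finite locally free group scheme over $S$. Suppose that $H^{i_0}(BG_k,\omega^{-1})\ne0$.

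Then there are a smooth projective $O$-scheme $X$ of relative dimension $n$, with geometrically connected fibres, and an ample line bundle $L$ on $X$, such that $H^i(X_k,L^{-1})\neq0$ for $i_0\le i\le n$.
\end{proposition}

\begin{proof}
Replace $G$ by $G\times\Z/p$. Since $H^j(\Z/p,k)\neq0$ for all $j\ge0$, the K\"unneth formula gives $H^i(BG_k,\omega^{-1})\neq0$ for all $i\ge i_0$.

\emph{Step 1: an action that is free outside large codimension.}
Let $G$ act on $\mathcal End(\cO_G)$ by left multiplication through the regular representation, and trivially on $\cO_S$. Let $\bP\to S$ be the bundle of lines in
\[
\bigl(\mathcal End(\cO_G)\oplus\cO_S\bigr)^{\oplus(n+1)},
\]
and let $d$ be its relative dimension. Write its points as $[(v_j,t_j)_{0\le j\le n}]$. Let $Z\subset\bP$ be defined by $t_j\det v_j=0$ for all $j$. It has codimension $n+1$ in every fibre over $S$, so $\dim Z_k=d-1$.

The open set $\bP^\circ=\bP\setminus Z$ is $G$-stable, and the action on it is scheme-theoretically free. Indeed, suppose $(gv_j,t_j)=c(v_j,t_j)$ with $t_j$ and $v_j$ invertible. Then $c=1$ and $g=1$.

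Let $q:\bP\to M=\bP/G$ be the quotient. It is finite and surjective, and $M$ is projective over $O$, being the relative Proj of the algebra of invariants. The set $M^\circ=M\setminus q(Z)$ has inverse image $\bP^\circ$, and $\bP^\circ\to M^\circ$ is a $G$-torsor \cite[V, Thm.~4.1]{SGA3}. So $M^\circ$ has a finite faithfully flat cover that is smooth over $O$, and is therefore smooth over $O$.

\emph{Step 2: a complete intersection finite over $S$.}
Embed $M$ in a projective space over $O$. The bundle $H=q^*\cO(1)$ is ample and $G$-linearized. Below, $N$ stands for either $\cO$ or $\omega^{-1}$. By Serre duality and Serre vanishing on the smooth $(n+d)$-fold $\bP_k$, we can fix $m\ge n$ such that
\begin{equation}\label{serre}
H^t\bigl(\bP_k,H^{-jm}\otimes N\otimes\cO_G^{\otimes s}\bigr)=0
\qquad (t<n+d,\ \ 0\le s<n+d,\ \ 1\le j\le d).
\end{equation}

We choose general forms $g_1,\dots,g_d$ of degree $m$ over $k$, one after another, so that the zero scheme $M_j\subset M_k$ of $g_1,\dots,g_j$ satisfies:
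\begin{enumerate}
\item[(a)] $\dim (M_j\cap q(Z_k))\le d-1-j$;
\item[(b)] $M_j\cap M_k^\circ$ is smooth of codimension $j$ in $M_k^\circ$;
\item[(c)] all fibres of $M_j\to S_k$ have dimension at most $d-j$.
\end{enumerate}
Suppose this holds for some $j<d$. A general $g_{j+1}$ preserves (a), and it preserves (b) by Bertini's theorem. For (c), consider the closed set of pairs $(s,g)$ such that the fibre of $M_j\cap\{g=0\}$ over $s\in S_k$ has dimension at least $d-j$. For a fixed closed point $s$, such a $g$ vanishes on one of finitely many subvarieties of positive dimension. Each of these imposes at least $m+1>\dim S_k$ independent linear conditions on $g$. So a general $g$ occurs in no such pair.

Lift the $g_j$ to forms over $O$, and let $X\subset M$ be their zero scheme. Since $X$ is proper over $O$, an open subset of $X$ that contains $X_k$ is all of $X$. Thus (a) gives $X\subset M^\circ$, (b) shows that $X$ is smooth over $O$ of relative dimension $n$, and (c) shows that $X\to S$ is finite. The pullback $L$ of $\omega$ to $X$ is therefore ample.

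\emph{Step 3: cohomology.}
We have $X_k=[q^{-1}(X_k)/G]$, and $q^{-1}(X_k)$ is a complete intersection of $d$ invariant sections of $H^m$ in $\bP_k$. Its ideal $\mathcal I$ has an equivariant Koszul resolution whose term in homological degree $j-1$ is a sum of copies of $H^{-jm}$, for $1\le j\le d$.

For an equivariant vector bundle $\mathcal F$ on $\bP_k$ there is a descent spectral sequence
\[
E_1^{s,t}=H^t(\bP_k,\mathcal F\otimes\cO_G^{\otimes s})\Longrightarrow H^{s+t}([\bP_k/G],\mathcal F).
\]
By \eqref{serre}, $H^i([\bP_k/G],H^{-jm}\otimes N)=0$ for $i<n+d$ and $1\le j\le d$. The Koszul resolution has length $d-1$, so $H^i([\bP_k/G],\mathcal I\otimes N)=0$ for $i\le n$. Since $[\bP_k/G]$ is a projective bundle over $BG_k$, the map
\[
H^i(BG_k,N)=H^i([\bP_k/G],N)\longrightarrow H^i(X_k,N)
\]
is injective for $i\le n$ and bijective for $i<n$. Taking $N=\omega^{-1}$ gives the nonvanishing. Taking $N=\cO$ gives $H^0(X_k,\cO)=k$, so both fibres of $X$ are geometrically connected.
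\end{proof}

The next lemma produces classes on classifying stacks. A $p$-divisible group over a base on which $p$ is nilpotent is called \emph{formal} if its geometric fibres are connected. It is then a formal Lie group \cite[Ch.~II]{Me}.

\begin{lemma}\label{cup}
Let $T$ be a $k$-variety and $N$ a vector bundle on $T$. Let $Z_1,\dots,Z_b$ be formal $p$-divisible groups over $T$, and let $G$ be the Cartier dual of $(Z_1\times\dots\times Z_b)[p]$. For $0\le a\le p-1$ there is an injection
\[
H^a(T,\Lie Z_1\otimes\dots\otimes\Lie Z_b\otimes N)\hookrightarrow H^{a+b}(BG,N).
\]
\end{lemma}

\begin{proof}
Put $Z=\prod Z_j$ and $\mathcal T=\bigotimes\Lie Z_j$. Let $\mathfrak m$ be the augmentation ideal of the formal Lie group $Z$, and let $D=\varinjlim_j(\cO_Z/\mathfrak m^j)^\vee$ be its coalgebra of distributions. Since $Z[p]$ is an infinitesimal subscheme of $Z$, the coalgebra $\cO_G=\cO_{Z[p]}^\vee$ embeds in $D$. The primitive elements $\Lie Z\subset D$ lie in $\cO_G$, because $[p]^*\mathfrak m\subset\mathfrak m^2$ in characteristic $p$. A tensor product of primitive elements is a cocycle. We obtain maps of complexes
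\[
\mathcal T[-b]\longrightarrow C(\cO_G)\longrightarrow C(D).
\]
It suffices to show that the composite, tensored with $N$, is injective on $\mathbb H^{a+b}$.

Locally, choose coordinates $t_1,\dots,t_c$ on $Z$. Then $C(D)$ is the graded dual of the bar complex of the augmented algebra $\cO_T[t_1,\dots,t_c]$. So it computes $\mathrm{Ext}^*_{\cO_T[t_1,\dots,t_c]}(\cO_T,\cO_T)$, which is an exterior algebra in every characteristic. Cup product therefore gives canonical isomorphisms $\Lambda^t\Lie Z\cong\mathcal H^t(C(D))$. On $\mathcal H^b$, our composite is the inclusion of the direct summand $\mathcal T$ in $\Lambda^b(\bigoplus\Lie Z_j)$.

It remains to show that no nonzero differential arrives at position $(a,b)$ in the spectral sequence
\[
E_2^{s,t}=H^s(T,\Lambda^t\Lie Z\otimes N)\Longrightarrow \mathbb H^{s+t}(T,C(D)\otimes N).
\]
Let $g\in\Z$ be a primitive root modulo $p$. The automorphism $[g]$ of $Z$ acts on the spectral sequence, and it acts on the row $t$ by $g^t$. A differential $d_r$ arriving at $(a,b)$ starts at $(a-r,b+r-1)$, where $2\le r\le a$. Then $1\le r-1\le p-2$, so $g^{b+r-1}\neq g^b$ in $k$. Hence this differential is zero.
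\end{proof}

\section{Exterior powers over the Witt vectors}

We first recall Zink's displays. Let $R$ be a $p$-adically complete, $p$-torsion-free $W$-algebra with $R/p$ of finite type over $k$. Let $\sigma$ be the Frobenius of the Witt ring $W(R)$, and let $I=\ker(W(R)\to R)$. The ring $W(R)$ is $p$-torsion-free and $I$-adically complete.

Over such a ring, a \emph{display} \cite[Def.~1, Lemma 9]{Zi} amounts to a triple $(P,Q,\varphi)$. Here $P$ is a finite projective $W(R)$-module, $Q\subset P$ is a submodule, and $\varphi:P\to P$ is $\sigma$-linear. One requires that there be a decomposition
\[
P=U\oplus T,\qquad Q=U\oplus IT,
\]
such that
\[
\varphi|_U=p\Psi|_U,\qquad \varphi|_T=\Psi|_T
\]
for a $\sigma$-linear map $\Psi$ whose linearization $\Psi^\sharp:\sigma^*P\to P$ is bijective. Such a $\Psi$ then exists for every decomposition with $Q=U\oplus IT$. The display is \emph{nilpotent} if some iterate of
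\[
\nu=(1_{\sigma^*U}\oplus p\cdot1_{\sigma^*T})\circ(\Psi^\sharp)^{-1}:P\to\sigma^*P
\]
vanishes modulo $I+pW(R)$.

\begin{cited}[Zink {\cite[Thms.~6 and 9]{Zi}}; see also Lau {\cite[Prop.~2.1, Thm.~5.1]{La}}]
Nilpotent displays over $R$ are equivalent to formal $p$-divisible groups over $\Spf R$, compatibly with base change. If $Y$ corresponds to $(P,Q,\varphi)$, then $P/Q=\Lie Y$ and $Q/IP=\omega_{Y^\vee}$, functorially.
\end{cited}

Now let $K$ be the unramified quadratic extension of $\Q_p$, so that $O=W$. Take $S,\omega,\cG$ from Proposition~\ref{base}.

\begin{proposition}\label{wedge}
There is a vector bundle $V$ on $S_k$ with the following properties.
\begin{enumerate}
\item[(i)] $\omega|_{S_k}$ is a subbundle of $F^*V$.
\item[(ii)] For every $r\ge1$ there is a formal $p$-divisible group $Y_r$ over $\widehat S$ such that $\Lambda^rV$ is a direct summand of $(\Lie Y_r)|_{S_k}$.
\end{enumerate}
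\end{proposition}

\begin{proof}
Put $Y=\cG^\vee$. The multiplicative part of a geometric fibre of $\cG$ carries an action of $\cO_K$, so its height is even. Its height equals its dimension, which is at most one. So it is trivial, and $Y$ is formal.

Let $(P,Q,\varphi)$ be the display of $Y$ over an affine open $\Spf R\subset\widehat S$. The map $\cO_K=W(\mathbb F_{p^2})\to R$ lifts canonically to a map $\cO_K\to W(R)$ that commutes with Frobenius. The action of $\cO_K$ on $Y$ gives decompositions
\[
P=P_0\oplus P_1,\qquad Q=Q_0\oplus Q_1,
\]
where $\cO_K$ acts on $P_0$ through this map and on $P_1$ through its conjugate. The operator $\varphi$ interchanges $P_0$ and $P_1$. Since $Q/IP=\omega_\cG$, we have
\[
Q_0/IP_0=\omega,\qquad Q_1=IP_1 .
\]
Lift a splitting of $Q_0/IP_0\subset P_0/IP_0$ to a decomposition $P_0=U\oplus T_0$. Then $U$ has rank one and $Q_0=U\oplus IT_0$. Put $T=T_0\oplus P_1$. The corresponding $\Psi$ also interchanges $P_0$ and $P_1$.

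Define $V=(P_1/Q_1)\otimes_R R/p$. This is an $\cO_K$-eigenbundle of $(\Lie Y)|_{S_k}$, so it is globally defined. As $\varphi=\Psi$ on $P_1$, the operator $\varphi$ gives an isomorphism $\sigma^*P_1\cong P_0$. The map $\sigma$ induces the absolute Frobenius on $W(R)/(I+pW(R))=R/p$. Hence there is a canonical isomorphism
\[
F^*V\cong(P_0/IP_0)\otimes_RR/p .
\]
The right side contains $\omega|_{S_k}$ as a subbundle. This proves (i).

For (ii), define
\begin{gather*}
P^{(r)}=\Lambda^rP_0\oplus\Lambda^rP_1,\qquad \varphi^{(r)}=\Lambda^r\varphi,\\
Q^{(r)}=\ker\bigl(P^{(r)}\to\Lambda^r(P_0/Q_0)\oplus\Lambda^r(P_1/Q_1)\bigr).
\end{gather*}
Because $U$ has rank one, $P^{(r)}=U^{(r)}\oplus T^{(r)}$ with
\[
U^{(r)}=U\otimes\Lambda^{r-1}T_0,\qquad T^{(r)}=\Lambda^rT_0\oplus\Lambda^rP_1,
\]
and $Q^{(r)}=U^{(r)}\oplus IT^{(r)}$. The operator $\varphi^{(r)}$ equals $p\Lambda^r\Psi$ on $U^{(r)}$ and $\Lambda^r\Psi$ on $T^{(r)}$. The linearization of $\Lambda^r\Psi$ on $P^{(r)}$ is bijective. So $(P^{(r)},Q^{(r)},\varphi^{(r)})$ is a display.

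Its operator $\nu$ maps $\Lambda^rP_0$ into $p\,\sigma^*\Lambda^rP_1$, and $\Lambda^rP_1$ into $\sigma^*\Lambda^rP_0$. The second iterate of $\nu$ is thus divisible by $p$, and the display is nilpotent.

The definition of the triple does not use $U$ or $T_0$, and it commutes with restriction to smaller affine opens. The associated formal $p$-divisible groups therefore glue to a group $Y_r$ over $\widehat S$. Its Lie algebra is $\Lambda^r(P_0/Q_0)\oplus\Lambda^r(P_1/Q_1)$, and the second summand restricts to $\Lambda^rV$ on $S_k$.
\end{proof}

\section{Proof of Theorem~\ref{A}}

Let $n>p$, and take $S,\omega,V,Y_r$ as in Proposition~\ref{wedge}. The $p$-th power map embeds $F^*V$ in $\Sym^pV$. By Proposition~\ref{wedge}(i),
\[
H^0(S_k,\Sym^pV\otimes\omega^{-1})\neq0 .
\]
The Koszul complex
\[
0\to\Lambda^pV\to\Lambda^{p-1}V\otimes V\to\dots\to V\otimes\Sym^{p-1}V\to\Sym^pV\to0
\]
is exact in every characteristic. Its term $\Lambda^rV\otimes\Sym^{p-r}V$ lies in homological degree $r-1$ of the resolution of $\Sym^pV$. So there is an $r$ with $1\le r\le p$ and
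\[
H^{r-1}(S_k,\Lambda^rV\otimes\Sym^{p-r}V\otimes\omega^{-1})\neq0 .
\]
Since $(p-r)!$ is invertible, $\Sym^{p-r}V$ is a direct summand of $V^{\otimes(p-r)}$. Proposition~\ref{wedge}(ii) now gives
\begin{equation}\label{class}
H^{r-1}\bigl(S_k,\Lie Y_r\otimes(\Lie Y_1)^{\otimes(p-r)}\otimes\omega^{-1}\bigr)\neq0 .
\end{equation}

The Cartier dual of $(Y_r\times Y_1^{p-r})[p]$ is a finite locally free group scheme over $\widehat S$. Since $S$ is projective over $W$, Grothendieck's existence theorem algebraizes its Hopf algebra. We obtain a finite locally free group scheme $G$ over $S$. Apply Lemma~\ref{cup} to \eqref{class}, with $a=r-1\le p-1$ and $b=p-r+1$. It gives
\[
H^p(BG_k,\omega^{-1})\neq0 .
\]
Theorem~\ref{A} follows from Proposition~\ref{approx}. \qed

\medskip
The other extreme case of \eqref{DIR} in total degree $p$ fails on the same variety. The argument also gives a new proof of Petrov's theorem that the de Rham complex of a liftable variety need not decompose.

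\begin{corollary}\label{forms}
Let $(X,L)$ be as in Theorem~\ref{A}. Then $H^0(X_k,\Omega^p\otimes L^{-p^s})\neq0$ for some $s\ge1$. Moreover, $\tau_{\le p}F_*\Omega^\bullet_{X_k}$ is not quasi-isomorphic to the sum of its shifted cohomology sheaves.
\end{corollary}

\begin{proof}
Consider $\bigoplus_{a+b=p}H^b(X_k,\Omega^a\otimes L^{-p^s})$. It is nonzero for $s=0$. It is zero for large $s$, because $p<n$. Take the largest $s$ for which it is nonzero. Put $M=L^{p^s}$ and $\mathcal K=F_*\Omega^\bullet_{X_k}\otimes M^{-1}$.

The terms of $\mathcal K$ are $F_*(\Omega^a\otimes M^{-p})$, so $\mathbb H^p(\mathcal K)=0$ by the choice of $s$. The map $\mathbb H^p(\tau_{<p}\mathcal K)\to\mathbb H^p(\mathcal K)$ is injective. By \cite[Thm.~2.1]{DI},
\[
\tau_{<p}\mathcal K\simeq\bigoplus_{a<p}\Omega^a\otimes M^{-1}[-a].
\]
Hence $H^{p-a}(\Omega^a\otimes M^{-1})=0$ for $a<p$. It follows that $s\ge1$ and that $H^0(\Omega^p\otimes M^{-1})\neq0$. A decomposition of $\tau_{\le p}F_*\Omega^\bullet_{X_k}$ would make this group a summand of $\mathbb H^p(\tau_{\le p}\mathcal K)=\mathbb H^p(\mathcal K)=0$.
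\end{proof}

\section{Proof of Theorem~\ref{B}}

Let $e=2p+1$ and $K=\Q_p(\pi)$ with $\pi^e=p$, so that $O=W[\pi]$. Take $S,\omega,\cG$ from Proposition~\ref{base}. The endomorphism $\pi$ of $\cG$ is an isogeny, so $\cG[\pi]$ is finite locally free over $\widehat S$.

\begin{lemma}\label{hom}
Over $S_k$ there is a nonzero homomorphism from $F^*(\cG_k[\pi])$ to the vector group $\omega^{-1}$.
\end{lemma}

\begin{proof}
Let $\mathrm{Fr}:\cG_k\to F^*\cG_k$ be the relative Frobenius. We use the classification of finite locally free groups of height one by their restricted Lie algebras \cite[VII$_{\rm A}$, \S7]{SGA3}.

The endomorphism $\pi$ is zero on $\Lie\cG_k$, so it kills $\ker\mathrm{Fr}$. Thus $\pi=v\circ\mathrm{Fr}$ for an isogeny $v:F^*\cG_k\to\cG_k$. As $\mathrm{Fr}$ is an epimorphism commuting with $\pi$, we also have $\mathrm{Fr}\circ v=\pi$. So $v$ restricts to an epimorphism $F^*(\cG_k[\pi])\to\ker\mathrm{Fr}$.

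The Verschiebung of $\cG_k$ is $\pi^{e-1}v$, which is zero on Lie algebras. So the $p$-operation on $\Lie(\ker\mathrm{Fr})=\omega^{-1}$ is zero. Hence $\ker\mathrm{Fr}$ is isomorphic to the Frobenius kernel of the vector group $\omega^{-1}$.
\end{proof}

We lift this Frobenius twist by Newton's method, in the spirit of \cite[\S1]{Fo}.

\begin{lemma}\label{lift}
There is a finite locally free group scheme $G$ over $S$ with $G_k\cong F^*(\cG_k[\pi])$.
\end{lemma}

\begin{proof}
Let $H$ be the pullback of $\cG[\pi]\otimes O/p$ by the absolute Frobenius of $S\otimes O/p$. Then $H_k=F^*(\cG_k[\pi])$. Let $\Spf R\subset\widehat S$ be an affine open. For every $\pi$-adically complete, $\pi$-torsion-free $R$-algebra $C$, define the group
\[
\Phi(C)=\im\bigl(H(C/\pi^{e})\to H(C/\pi^{p+1})\bigr).
\]
We show that this functor is represented by a finite free $R$-algebra when the open set is small enough.

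A closed fibre of $\cG[\pi]$ is a disjoint union of schemes of the form $\Spec k[t]/(t^j)$, because $\cG$ has dimension one. So it embeds in $\mathbb A^1_k$. By Nakayama's lemma we may assume that $\cG[\pi]=\Spec R[t]/(f)$ with $f$ monic. The module of invariant differentials of $\cG[\pi]$ is $\omega/\pi\omega$. Computing the annihilator of $\Omega^1_{\cG[\pi]/R}$ in two ways shows that $f'$ and $\pi$ generate the same ideal of $R[t]/(f)$. In particular, $\pi\in(f,f')$.

Raise the coefficients of $f$ to the $p$-th power, and call the resulting monic polynomial $g\in R[t]$. Then $H=\Spec (R/p)[t]/(g)$, and $\pi^p\in(g,g',\pi^e)$. Put $A=R[t]/(g)$. Since $e>p$ and $A$ is complete, $g'$ divides $\pi^p$ in $A$. Choose $b\in R[t]$ with $bg'\equiv\pi^p \pmod g$.

We claim that reduction modulo $\pi^{p+1}$ is a bijection from the roots of $g$ in $C$ to $\Phi(C)$.

For surjectivity, let $s\in C$ satisfy $g(s)=\pi^ec$. Then $b(s)g'(s)=\pi^pu$ with $u$ a unit. Since $e=2p+1$, Taylor expansion gives
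\[
g\bigl(s+\pi^{p+1}b(s)y\bigr)=\pi^{e}\bigl(c+uy+\pi y^2\rho(y)\bigr)
\]
for some $\rho\in C[y]$. By Hensel's lemma the right side has a root $y\in C$.

For injectivity, let $s$ and $s+\delta$ be roots, with $\delta\in\pi^{p+1}C$. For some $c'\in C$,
\[
0=b(s)\bigl(g(s+\delta)-g(s)\bigr)=\delta(\pi^p+\delta c').
\]
The last factor is $\pi^p$ times a unit, so $\delta=0$. This proves the claim.

Thus $A$ represents $\Phi$. The tensor powers of $A$ are among the allowed algebras $C$, so Yoneda's lemma makes $A$ a Hopf algebra. The map $\Phi(C)\to H(C/\pi^{p+1})$ is a homomorphism, given by reduction of roots. Taking $C=A$ and $C=A\otimes_RA$, we see that it identifies $\Spec A$ with $H$ modulo $\pi^{p+1}$, as group schemes.

The functor $\Phi$ and its map to $H$ do not depend on the choice of $t$. So these group schemes glue over $\widehat S$ to a lift of $H_k$. Grothendieck's existence theorem algebraizes it.
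\end{proof}

Take $G$ from Lemma~\ref{lift}. The homomorphism of Lemma~\ref{hom} is a nonzero global $1$-cocycle of $C(\cO_{G_k})\otimes\omega^{-1}$. The differential of this complex in degree zero vanishes, so the cocycle gives a nonzero section of its first cohomology sheaf. Hence $H^1(BG_k,\omega^{-1})\neq0$. Theorem~\ref{B} follows from Proposition~\ref{approx}. \qed

\section{Proof of Theorem~\ref{C}}\label{fano}

Let $\Gr$ be the Grassmannian of rank two quotients of $\Z^m$. The bundle $\Gamma^p\cQ$ has rank $p+1$ and determinant $(\det\cQ)^{p(p+1)/2}$. So $X$ is smooth over $\Z$ of relative dimension $2(m-2)+p=p(p+2)$.

Write $\xi$ for the class of $\cO_X(1)$ and $\eta$ for the pullback of $\det\cQ$. The bundle $\Gamma^p\cQ$ is a quotient of the trivial bundle with fibre $\Gamma^p\Z^m$. So $X$ is closed in $\mathbb P(\Gamma^p\Z^m)\times\Gr$, and $a\xi+b\eta$ is very ample for $a,b\ge1$. The canonical class is
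\[
K_X=-(p+1)\xi+\Bigl(\tbinom{p+1}2-m\Bigr)\eta=-(p+1)\xi-2\eta .
\]
Thus $X$ is Fano. Let $L=(p+2)\xi+\eta$. It is very ample, and $K_X+L=\xi-\eta$. Write $(-1)$ for the twist by $(\det\cQ)^{-1}$. Over any field,
\begin{equation}\label{push}
H^i(X,K_X\otimes L)=H^i(\Gr,\Gamma^p\cQ(-1)).
\end{equation}

We need two facts, valid over any field and for all $j\ge0$:
\begin{equation}\label{bott}
R\Gamma(\Gr,\Sym^j\cQ)=H^0(\mathbb P^{m-1},\cO(j))[0],\qquad R\Gamma(\Gr,\Sym^j\cQ(-1))=0 .
\end{equation}
To see them, compute on the flag variety $\mathbb P(\cQ)$ and project to $\mathbb P^{m-1}$. This projection is a $\mathbb P^{m-2}$-bundle. The bundle $\cO_{\mathbb P(\cQ)}(1)$ is pulled back from $\mathbb P^{m-1}$, and $\det\cQ$ has degree one on the fibres.

Now work over $k$. The derivative $\Sym^p\cQ\to\Sym^{p-1}\cQ\otimes\cQ$ has kernel $F^*\cQ$ on every fibre. By Euler's formula it lands in the kernel of multiplication, which is $\Sym^{p-2}\cQ\otimes\det\cQ$. Comparing ranks gives the first of the exact sequences
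\begin{gather*}
0\to F^*\cQ\to\Sym^p\cQ\to\Sym^{p-2}\cQ\otimes\det\cQ\to0,\\
0\to\Sym^{p-2}\cQ\otimes\det\cQ\to\Gamma^p\cQ\to F^*\cQ\to0 .
\end{gather*}
The second is the dual of the first one for $\cQ^\vee$, since $\Gamma^{p-2}\cong\Sym^{p-2}$.

Twist both sequences by $(-1)$ and use \eqref{bott}. The first shows that $(F^*\cQ)(-1)$ has cohomology only in degree one, where it is $\Sym^{p-2}(k^m)$. The second then gives
\[
H^0(\Gr_k,\Gamma^p\cQ(-1))\cong H^1(\Gr_k,\Gamma^p\cQ(-1))\cong\Sym^{p-2}(k^m).
\]
By \eqref{push}, this proves Theorem~\ref{C}. \qed

\medskip
In characteristic zero $\Gamma^p\cQ\cong\Sym^p\cQ$, so $K_X\otimes L$ has no cohomology there, by \eqref{bott}. Its sections in characteristic $p$ therefore do not lift. This has a consequence for plurigenera.

\begin{corollary}
For every $p$ there is a smooth projective $W$-scheme $Z$ with ample relative canonical bundle such that $h^0(K_Z^{2})$ is strictly larger on the special fibre than on the generic fibre.
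\end{corollary}

\begin{proof}
Embed $X_W$ by the very ample bundle $M=L\otimes K_X^{-1}$. Let $Z$ be the intersection of the projective cone over $X_W$ with a quadric whose reduction is general. It misses the vertex and is smooth over $W$ by Bertini's theorem. Projection from the vertex is a double cover $f:Z\to X_W$ with $f_*\cO_Z=\cO\oplus M^{-1}$ and $K_Z=f^*(K_X\otimes M)=f^*L$. On each fibre,
\[
h^0(K_Z^2)=h^0(L^2)+h^0(K_X\otimes L).
\]
The first term does not decrease under specialization, and the second strictly increases.
\end{proof}

\end{document}
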